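\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{maint}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}

\newcommand\q{\mathbb{Q}}
\newcommand\z{\mathbb{Z}}
\newcommand\p{\mathbb{P}}
\newcommand\ql{\mathbb{Q}_l}
\newcommand\qlb{\overline{\mathbb{Q}}_l}
\newcommand\zl{\mathbb{Z}_l}
\newcommand\fl{\mathbb{F}_l}
\newcommand\fp{\mathbb{F}_p}
\newcommand\dmc{DM_c}
\newcommand\mm{MM}
\newcommand\ca{\mathcal{A}}
\newcommand\ck{\mathcal{K}}
\newcommand\cv{\mathcal{V}}
\newcommand\ch{\mathcal{H}}
\newcommand\pt{\mathrm{pt}}
\DeclareMathOperator\ho{Hom}
\DeclareMathOperator\ext{Ext}
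\DeclareMathOperator\ke{Ker}
\DeclareMathOperator\imm{Im}
\DeclareMathOperator\co{Cone}
\DeclareMathOperator\spe{Spec}
\DeclareMathOperator\tr{tr}

\begin{document}

\title{Mixed motivic sheaves over excellent schemes:\\ weights and the comparison with motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assume that the motivic $t$-structure exists over algebraically closed fields. We prove that for any excellent finite-dimensional separated scheme $S$ with a dimension function, of equal or mixed characteristic, the category $\dmc(S)$ of constructible Beilinson motives carries a motivic $t$-structure that is transversal to the Chow weight structure. Moreover, $\dmc(S)$ is the bounded derived category of the heart. Thus mixed motivic sheaves over $S$ have weight filtrations with semisimple factors, and their extension groups compute motivic cohomology. No other conjecture is assumed, and $S$ need not be of finite type over any base.
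\end{abstract}

\tableofcontents

\section*{Introduction}

According to Beilinson (\S5.10 of \cite{beilh}), a scheme $S$ should carry an abelian category $\mm(S)$ of mixed motivic sheaves. Its objects should have weight filtrations with semisimple factors, and its extension groups should compute motivic cohomology. One expects $\mm(S)$ to be the heart of a \emph{motivic} $t$-structure on $\dmc(S)$, that is, of a $t$-structure induced from the perverse one by the \'etale realization.

Bondarko \cite{bmm} reduced a part of this picture to the case of fields. Assuming that the motivic $t$-structure exists over universal domains, he constructed it over \emph{reasonable} schemes (those of finite type over an excellent regular scheme of dimension at most $1$). He proved that it is transversal to the Chow weight structure over the smaller class of \emph{very reasonable} schemes, under an additional semisimplicity assumption in positive characteristic. That class contains varieties over fields. It excludes $\spe\z$, and the argument does not cover $\spe K[[t]]$; see Remark 2.1.2(IV) of \cite{bmm}. The comparison of extension groups with motivic cohomology was not treated there. Tubach \cite{tub} later proved it for schemes of finite type over a field of characteristic $0$, using Nori motives.

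We obtain both of Beilinson's predictions over all excellent schemes with a dimension function.

\begin{maint}
Let $S$ be an excellent Noetherian separated scheme of finite dimension, endowed with a dimension function. Suppose that for each residue characteristic $p$ of $S$ the motivic $t$-structure exists over a universal domain of characteristic $p$. Then the following statements hold.

I. The motivic $t$-structure exists on $\dmc(S)$.

II. It is transversal to the Chow weight structure.

III. For all $M,N\in\mm(S)$ and $n\ge0$ the map
$$\ext^n_{\mm(S)}(M,N)\to\ho_{\dmc(S)}(M,N[n])$$
is bijective. Hence $D^b(\mm(S))\cong\dmc(S)$.
\end{maint}

Every irreducible or local excellent scheme has a dimension function, so the theorem applies, for instance, to $\spe\z_p[[x_1,\dots,x_n]]$. One cannot use functions other than dimension functions in II; see Remark \ref{rsharp}. The theorem remains conditional: we prove nothing about the existence of the $t$-structure over fields.

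Assertion I follows from Bondarko's argument. Our two main points are the passage to arbitrary excellent schemes in II, and assertion III in positive and mixed characteristic.

We prove II by an induction with two alternating steps. The first goes from local schemes of dimension $n$ to schemes of finite type over them; it detects weights by pushing forward along a generic cyclic cover. The second goes from these to local schemes of dimension $n+1$. It uses Gabber's algebraization theorem, as do the inductions in \cite{ilo}. A motive need not descend to the algebraization, but we show that it is enough to descend its realization modulo $l$.

The induction starts with traits. There we need the local invariant cycle theorem, which is known to follow from Grothendieck's standard conjectures including the one of Hodge type (Bloch, Gillet and Soul\'e \cite{bgs}, M. Saito \cite{sai}). Since we do not assume these conjectures, we derive them from our hypothesis. In characteristic $0$ this is due to Beilinson \cite{beiln}.

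The proof of III follows the plan of Beilinson's theorem on the derived category of perverse sheaves \cite{beilp}. In place of nearby cycles it uses a lemma on Kummer twists that holds for any function on an excellent scheme. For fields of characteristic $0$ we quote \cite{tub}.

The paper is organized as follows. In \S\ref{sprel} we collect the facts that we use and prove I. In \S\ref{sfields} we study pure motives over fields. Assertions II and III are proved in \S\ref{sweights} and \S\ref{sext}, when some prime is invertible on $S$. In \S\ref{ssupl} we remove this restriction and list some consequences.

\begin{notat}
All schemes are excellent, Noetherian, separated and of finite dimension. Until \S\ref{ssupl} we fix a prime $l$ that is invertible on all of them.

Our sign convention for weights is that of \cite{bmm}: the shift $[1]$ raises weights by $1$, and there are no non-zero morphisms from $w_{\le m}$ to $w_{\ge m+1}$. Objects of $w_{\le m}\cap w_{\ge m}$ are \emph{pure of weight $m$}. For a motive $M$ we write $H^iM$ for its cohomology with respect to the motivic $t$-structure. For a variety $Y$ we write $H^*(Y)$ for its geometric $l$-adic cohomology, and we omit Tate twists in computations with it. A \emph{trait} is the spectrum of a complete discrete valuation ring.
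\end{notat}

\section{Preliminaries on motives, weights, and the motivic $t$-structure}\label{sprel}

In \S\ref{sfacts} we recall the formalism of motives and of perverse sheaves. In \S\ref{smts} we construct the motivic $t$-structure and reformulate transversality.

\subsection{Motives and sheaves over excellent schemes}\label{sfacts}

A \emph{dimension function} on $S$ is a map $\delta:S\to\z$ such that $\delta(y)=\delta(x)+1$ whenever $x$ is an immediate specialization of $y$. Over a connected $S$ it is unique up to a constant. Changing the constant only shifts the $t$-structures below, so we normalize $\delta$ as convenient. For a field the default is $\delta=0$.

\begin{pr}\label{pfacts}
I. The categories $\dmc(-)$ have the six operations and satisfy localization, absolute purity and continuity. They are invariant under finite universal homeomorphisms. The functors $f_*$ and $f^!$ commute with pullback along regular morphisms. There is an exact tensor functor $R:\dmc(S)\to D^b_c(S,\ql)$ that commutes with all these operations.

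II. There is a bounded (Chow) weight structure $w$ on $\dmc(S)$. We have $M\in w_{\le m}$ (resp.\ $M\in w_{\ge m}$) if and only if $x^*M\in w_{\le m}$ (resp.\ $x^!M\in w_{\ge m}$) for all $x\in S$. For a quasi-projective $f$ the functors $f^*,f_!$ preserve $w_{\le m}$ and $f_*,f^!$ preserve $w_{\ge m}$. The twists $(r)[2r]$ are weight-exact. If $Y$ is regular then $\q_Y$ is pure of weight $0$. Over a perfect field the objects of weight $0$ are the Chow motives.

III. A dimension function defines a bounded perverse $t$-structure on $D^b_c(S,\ql)$. It is self-dual, and perverse sheaves have finite length. For an affine $f$ of finite type, $f_*$ is right $t$-exact and $f_!$ is left $t$-exact; both are $t$-exact if $f$ is also quasi-finite. Pullback along a regular morphism of connected schemes is $t$-exact up to a shift.
\end{pr}
\begin{proof}
For I see Chapters 4, 14 and 15 of \cite{cd}, and Theorem 7.2.24 of \cite{cdet}. For II see \S2.3 of \cite{brel}; cf.\ Theorem 2.3.1 and Remark 2.1.2(III.1) of \cite{bmm}. Assertion III is due to Gabber; see \cite{gab} and Expos\'es XIII and XV--XVII of \cite{ilo}.
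\end{proof}

\subsection{The motivic $t$-structure; nice schemes}\label{smts}

\begin{defi}
We say that the motivic $t$-structure $t_l$ \emph{exists over $S$} if the preimages under $R$ of the two halves of the perverse $t$-structure form a $t$-structure. Its heart is denoted by $\mm(S)$.

We call $S$ \emph{nice} if moreover $t_l$ is transversal to $w$. This means that for any $M\in\mm(S)$ and $m\in\z$ there is a subobject $M'\subset M$ with $M'\in w_{\le m}$ and $M/M'\in w_{\ge m+1}$.
\end{defi}

If $t_l$ exists then it is bounded, and $R$ is conservative. So $R$ is exact and faithful on $\mm(S)$, and objects of $\mm(S)$ have finite length. All exactness properties may be checked after applying $R$.

\medskip
\noindent\textbf{Standing assumption.} We only consider schemes such that $t_l$ exists over a universal domain of each of their residue characteristics. By Proposition 3.2.3(3) of \cite{bmm}, it then exists over all fields of these characteristics.

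\begin{pr}\label{pexist}
The $t$-structure $t_l$ exists over any $(S,\delta)$.
\end{pr}
\begin{proof}
We repeat the Noetherian induction of Theorem 3.1.4 of \cite{bmm}. Let $\eta$ be a generic point of $S$.

A morphism from $M\in t_l^{\le0}$ to $N\in t_l^{\ge1}$ vanishes at $\eta$, hence on an open $U\ni\eta$. So it comes from a morphism $i^*M\to i^!N$ over $S\setminus U$, which is zero by induction.

For any $M$, the $t_l$-decomposition of $\eta^*M$ spreads out to a triangle over an open $U$. Shrink $U$ so that $U_{red}$ is regular and the realizations have lisse cohomology. Then the triangle is a $t_l$-decomposition of $M|_U$. By induction and Proposition 1.5.3(I) of \cite{bmm}, it extends to a $t_l$-decomposition of $M$.
\end{proof}

The restriction of a simple object of $\mm(S)$ to a localization of $S$ is simple or zero. Indeed, by continuity a subobject of the restriction of $M$ comes from a morphism $N\to M$ over $S$, and hence from the image of $H^0N\to M$. In particular, simple objects have irreducible support.

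Let $X$ be integral with generic point $\eta$, and let $V\in\mm(\eta)$. Spread $V$ out over a regular open $j:U\to X$ on which its realization is lisse, and put $IC_X(V)=j_{!*}V$. This is the unique extension of $V$ having no non-zero subobject or quotient with smaller support. The functor $IC$ is additive. It commutes with finite surjective direct images and with regular pullbacks.

\begin{pr}\label{pnice}
I. $S$ is nice if and only if all simple objects of $\mm(S)$ are pure. This holds if all the local schemes of $S$ are nice. Subschemes of a nice scheme are nice.

II. Let $S$ be nice.

1. We have $M\in w_{\le m}$ (resp.\ $M\in w_{\ge m}$) if and only if, for all $k$, the simple subquotients of $H^kM$ have weights $\le m+k$ (resp.\ $\ge m+k$).

2. If $j:U\to S$ is open and $M\in\mm(U)$ is pure of weight $m$, then so is $j_{!*}M$.
\end{pr}
\begin{proof}
I. Over a nice scheme simple objects are clearly pure. Conversely, $\ext^1(A,B)=0$ for pure $A,B\in\mm(S)$ if the weight of $A$ is at most that of $B$. So if simple objects are pure, any composition series can be rearranged by increasing weight.

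If the local schemes are nice, the non-zero localizations of a simple object are pure. They all have the same weight, as one sees at the generic point of the support, and Proposition \ref{pfacts}(II) applies. Finally, a simple object $M$ over a subscheme $u:U\to S$ equals both $u^*$ and $u^!$ of the simple object $u_{!*}M$.

II. Assertion 1 is Proposition 1.4.2(II.5) of \cite{bmm}. It implies 2, because $j_{!*}M$ is a quotient of $H^0j_!M$ and a subobject of $H^0j_*M$.
\end{proof}

\section{On pure motives over fields}\label{sfields}

In \S\ref{ssemi} we show that all fields are nice. In \S\ref{ssign} we determine the sign of the intersection form on primitive algebraic classes. In \S\ref{sharm} we apply this to the special fibre of a semistable scheme.

\subsection{Semisimplicity}\label{ssemi}

For a smooth projective $f:Y\to\spe K$ put $h(Y)=f_*\q_Y$ and $h^i(Y)=H^ih(Y)$. The hard Lefschetz theorem holds for the $h^i(Y)$, and $h(Y)\cong\bigoplus h^i(Y)[-i]$; see \S1.4 of \cite{beiln}. So $h^i(Y)$ is pure of weight $i$, and the standard conjecture of Lefschetz type holds.

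\begin{pr}\label{pfield}
Any field $K$ is nice, and so is any scheme of finite type over $K$. Homological and numerical equivalence of cycles over $K$ coincide.
\end{pr}
\begin{proof}
We may assume that $K$ is perfect. Let $\ca_m\subset\mm(K)$ consist of the pure objects of weight $m$. Then $\ca_m\otimes\ca_{m'}\subset\ca_{m+m'}$ and $\ca_m^\vee=\ca_{-m}$.

Let $Q\in\ca_a$ with $a\le0$, and let $f:\q\to Q$ be non-zero. We claim that $a=0$ and that $f$ has a retraction. The Koszul complex
$$0\to\q\to Q\to\wedge^2Q\to\wedge^3Q\to\cdots$$
is finite and exact, since its realization is. For the kernels $Z_i\subset\wedge^iQ$ we have distinguished triangles $Z_i\to\wedge^iQ\to Z_{i+1}$. Descending induction gives $Z_i\in w_{\le a}$ for all $i\ge1$. Since $Z_1=\q$, we get $a=0$. Then $Z_2\to Z_1[1]$ vanishes, which proves the claim.

By duality, $\ho(\ca_m,\ca_{m'})=0$ for $m>m'$. Besides, for any non-zero $f:P\to P'$ in $\ca_m$ there is $g:P'\to P$ with $\tr(gf)=1$. Splitting off copies of $\q$ from $P^\vee\otimes P'$, we see that morphism spaces in $\ca_m$ are finite-dimensional. Nilpotent endomorphisms have trace $0$, so the endomorphism algebras are semisimple. Thus $\ca_m$ is semisimple abelian (Lemma 2 of \cite{ja}).

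We also have $\ho(\ca_m,\ca_{m'}[s])=0$ for $s<0$ and for $s>m-m'$, by the two orthogonality axioms. The cohomology objects of Chow motives lie in the $\ca_m$, so these categories generate $\dmc(K)$. Under these conditions Proposition 1.4.2(IV) of \cite{bmm} gives transversal bounded $t$- and weight structures, whose hearts are the extension closure of the $\ca_m$ and $\bigoplus\ca_m[-m]$. These hearts lie in those of $t_l$ and $w$, so the structures are $t_l$ and $w$. Hence $K$ is nice.

Since all fields in question are nice, so are schemes of finite type over $K$, by Theorem 3.4.1 of \cite{bmm}. Finally, a cycle with non-zero class gives a non-zero morphism $\q\to h^{2r}(Y)(r)$. A retraction is a cycle having intersection number $1$ with it.
\end{proof}

\subsection{The sign of the intersection form}\label{ssign}

In this subsection we do not use the standing assumption. Over $\overline{\mathbb F}_p$ we call a perverse $\qlb$-sheaf pure if it comes from a pure one over a finite field. The decomposition theorem and the hard Lefschetz theorem are then available (5.4.5 and 5.4.10 of \cite{bbd}).

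\begin{lem}\label{lperm}
Let $B$ be projective over $\overline{\mathbb F}_p$, and let $G$ be a pure perverse sheaf on $B$. Let $L,D$ be rational divisor classes with $L$ ample, and let $z\in\qlb$ generate an imaginary quadratic field. If $v\in H^{-1}(B,G)$ satisfies $L^2v=0$ and $Dv=zLv$, then $v=0$.
\end{lem}
\begin{proof}
We first recall the argument of Bloch and Gieseker \cite{bg}: for any such $B,G$ and ample classes $M_1,\dots,M_N$, the product $M_1\cdots M_N$ is injective on $H^{-N}(B,G)$. We may assume that the $M_j$ are line bundles. On $\pi:\p(\bigoplus M_j)\to B$ the tautological class $\xi$ is ample, and $\prod(\xi-M_j)=0$. Suppose that $u\neq0$ is killed by $\prod M_j$. Then
$$\Bigl(\xi^{N-1}-(M_1+\dots+M_N)\xi^{N-2}+\cdots\Bigr)u$$
is a non-zero class of degree $-1$ for $\pi^*G[N-1]$ that is killed by $\xi$. This contradicts hard Lefschetz.

Embed $\q(z)$ in $\mathbb C$. The numbers $a+bz$ with $a,b\in\mathbb R$ and $aL+bD$ ample form an open cone $\Omega\ni1$. Choose $N\ge2$ with $e^{\pi i/N}\in\Omega$. Consider the $N\times N$ matrix with $\lambda_{jj}=1$, $\lambda_{j,j+1}=e^{\pi i/N}$ (indices modulo $N$), and all other entries $0$. Its permanent is $0$, and the coefficient of $\lambda_{11}$ in the permanent is $1$. Approximate all the entries except $\lambda_{11}$ by elements of $\Omega\cap\q(z)$, and solve for $\lambda_{11}$. We obtain a matrix with entries $a_{jk}+b_{jk}z\in\Omega\cap\q(z)$ and permanent $0$.

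The rational classes $M_j=\sum_k pr_k^*(a_{jk}L+b_{jk}D)$ are ample on $B^N$. The class $M_1\cdots M_N\,v^{\boxtimes N}$ equals the permanent times $(Lv)^{\boxtimes N}$, so it is zero. The first paragraph, applied to $G^{\boxtimes N}$, gives $v=0$.
\end{proof}

The construction in the next proof was suggested by the study of hypersurfaces that contain a given cycle; cf.\ \cite{tho} and \cite{bp}.

\begin{pr}\label{psign}
Let $X$ be smooth projective of dimension $2r$ over an algebraically closed field, with an ample class $h$. If $\alpha\in H^{2r}(X)$ is the class of a rational cycle and $h\alpha=0$, then $(-1)^r\alpha^2\ge0$.
\end{pr}
\begin{proof}
By specialization we may work over $\overline{\mathbb F}_p$. We may assume that $r\ge1$, $X$ is connected, and $h$ is very ample. Suppose that $(-1)^r\alpha^2<0$.

\emph{Step 1: an indefinite plane.} On $X\times(\p^1)^{2r}$ let $\xi_i$ be the point classes of the factors $\p^1$. Put $h'=h+\sum\xi_i$ and $\beta=\prod_{i=1}^r(\xi_{2i-1}-\xi_{2i})$. Both $\alpha$ and $\beta$ are killed by $h'^{2r+1}$. Replace $(X,h)$ by a smooth intersection of $2r$ members of $|h'|$, with the class $h'$. By weak Lefschetz we now have $h\alpha=h\beta=0$. Moreover $\alpha\beta=0$, the sign of $\alpha^2$ is unchanged, and $\beta^2$ has sign $(-1)^r$. Let $W=\q\alpha\oplus\q\beta$, with the intersection form $\langle\,,\rangle$.

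\emph{Step 2: smooth representatives.} There are smooth connected $Z_\pm\subset X$ of dimension $r$ with
$$[Z_\pm]=z_\pm+c_\pm h^r,\qquad z_\pm=n_\pm(\alpha\pm\beta),\qquad n_\pm\in\q^*,\ c_\pm\in\q.$$
This is Kleiman's smoothing \cite{kle69}. In detail, there is a vector bundle $E$ whose Chern character is a non-zero multiple of $\alpha\pm\beta$ plus a polynomial in $h$. Twisting by $\mathcal O(1)$ preserves this form, so we may assume that $E(-1)$ is globally generated. Then $c_r(E)$ has the required form. It is the class of the degeneracy locus of $\operatorname{rk}E-r+1$ general sections. This locus is smooth, since sections generate $1$-jets and the next degeneracy locus has codimension $2r+2$. The universal locus is irreducible, so all the components of a general one have the same class. Take one of them.

\emph{Step 3: a family of operators on $W$.} Let $B$ be the blow-up of $\p^2$ at two points, with exceptional curves $C_\pm$ and point class $\pt$. Let $A$ be the blow-up of $X\times B$ along $Z_+\times C_+$ and $Z_-\times C_-$, with exceptional divisors $F_\pm$. Take a very ample class $\theta=mh+\lambda-F_+-F_-$ on $A$, with $\lambda$ ample on $B$ and $m\gg0$.

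Fix a sign and drop it from the notation. Let $N$ be the normal bundle of $Z$, and put $P(t)=\sum_ic_{r-i}(N)t^i$. The number $\nu=\int_ZP(-mh)$ is non-zero since $m\gg0$. The fibre of $F$ over a point of $C$ is the bundle of lines $F_0=\p(N\oplus\mathcal O)$ over $Z$. Let $\phi\in H^*(A)$ be the class of a fibre of $F_0\to Z$, and put $\zeta=-F|_F$.

The section $\p(\mathcal O)\subset F_0$ has class $P(\zeta)$. It is a limit of the subvarieties $Z\times\{b\}$, so its class in $A$ is $[Z]\cdot\pt$. Write $P(\zeta)-P(-mh)=(\zeta+mh)g$ on $F$, and put
$$u=(F\to A)_*g-cm^{-1}h^{r-1}[C]\in H^{2r}(A).$$
We have $\theta|_{F_0}=\zeta+mh$. Hence for any divisor class $D$ on $B$ and any $a\in W$,
$$\theta Du_\pm=(D\cdot C_\pm)(z_\pm\cdot\pt-\nu_\pm\phi_\pm),$$
$$\theta Da=(D\cdot\lambda)\,a\cdot\pt-\sum_\pm(D\cdot C_\pm)\langle a,z_\pm\rangle\phi_\pm.$$
So the class $v(a)=a-\sum_\pm\nu_\pm^{-1}\langle a,z_\pm\rangle u_\pm$ satisfies
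\begin{equation}\label{eT}
\theta D\,v(a)=T(D)a\cdot\pt,\qquad T(D)a=(D\cdot\lambda)a-\sum_\pm\frac{D\cdot C_\pm}{\nu_\pm}\langle a,z_\pm\rangle z_\pm.
\end{equation}

Choose a rational $D$ with $(D\cdot C_\pm)n_\pm^2/\nu_\pm=\pm1$. Then $T(D)$ is a scalar minus twice the operator $a\mapsto\langle a,\alpha\rangle\beta+\langle a,\beta\rangle\alpha$, whose square is $\langle\alpha,\alpha\rangle\langle\beta,\beta\rangle<0$. So $T(D)$ has non-real eigenvalues. For the pullback $L_0$ of a line, $T(L_0)$ is a positive scalar. Hence for an ample rational $L$ close to $L_0$ the operator $T(L)$ is invertible, and $T(L)^{-1}T(D)$ has an eigenvector $a\in W\otimes\qlb$ with an imaginary quadratic eigenvalue $z$.

\emph{Step 4: the contradiction.} Let $Y\in|\theta|$ be smooth. By (\ref{eT}) and weak Lefschetz, on $Y$ we have
$$Dv(a)=zLv(a),\qquad L^2v(a')=0,\qquad\int_YL\,v(a)v(a')=\langle T(L)a,a'\rangle$$
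for all $a'\in W\otimes\qlb$. The decomposition theorem for $Y\to B$ writes $H^*(Y)$ as a direct sum of $H^*(B)$-modules $H^*(B,G)$, with $G$ pure perverse. These lie in degrees $-2,\dots,2$. The components of $v(a)$ of degree $-2$ vanish by hard Lefschetz, and those of degree $-1$ vanish by Lemma \ref{lperm}. So $Lv(a)$ has components of degree $2$ only, and therefore lies in $L^2H^*(Y)$. Thus $\langle T(L)a,a'\rangle=0$ for all $a'$, which is absurd.
\end{proof}

\subsection{A Lefschetz property for semistable fibres}\label{sharm}

Let $Y$ be smooth, projective and equidimensional over an algebraically closed field. A polarization gives an action of $\mathfrak{sl}_2=\langle L,\Lambda,[L,\Lambda]\rangle$ on $H^*(Y)$ by algebraic correspondences. Put $\sigma=e^Le^{-\Lambda}e^L$ and $(x,y)=\int x\cdot\sigma y$. We call a subspace \emph{motivic} if it is the image of an algebraic correspondence. Homological motives form a semisimple abelian category by Proposition \ref{pfield}. So kernels of correspondences are motivic, and so are intersections and orthogonal complements of motivic subspaces.

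\begin{lem}\label{lpos}
The form $(\,,)$ is non-degenerate on each motivic subspace of $H^b(Y)$.
\end{lem}
\begin{proof}
Let $x$ be a primitive algebraic class of codimension $r$. Restricting to a linear section of dimension $2r$, Proposition \ref{psign} gives $(-1)^r\int L^{\dim Y-2r}x^2\ge0$. The operator $\sigma$ sends $L^jx$ to $(-1)^j$ times a positive multiple of $L^{\dim Y-2r-j}x$. Hence $(-1)^r(\,,)$ is positive semidefinite on all algebraic classes of codimension $r$. It is definite, since homological and numerical equivalence agree.

Now let $f$ be an algebraic projector onto the radical of a motivic subspace, and let $f^\dagger$ be its adjoint. Then $f^\dagger f=0$. On $Y\times Y$ we have $(f,f)=\pm\tr(f^\dagger f)=0$, and so $f=0$ (cf.\ Theorem 3.11 of \cite{kle68}).
\end{proof}

Call a graded space $E$ with an operator $L$ of degree $2$ \emph{Lefschetz with centre $n$} if all the maps $L^k:E^{n-k}\to E^{n+k}$ are bijective. This property passes to kernels, cokernels and extensions.

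Let $X$ be projective and strictly semistable of relative dimension $n$ over a trait, with an ample class $L$ and special fibre $D=\bigcup D_i$. Let $D^{(a)}$ be the disjoint union of the $(a+1)$-fold intersections of the $D_i$. Put $C^a=H^*(D^{(a)})$, with $H^b$ placed in degree $a+b$. Let $\rho:C^a\to C^{a+1}$ be the alternating sum of restrictions, and let $\gamma$ be its transpose. Since the divisor $\sum D_i$ is principal, we have $\rho\gamma+\gamma\rho=0$ on $C^a$ for $a>0$. For the same reason, the Gysin map from $D^{(0)}$ to $X$ followed by restriction to $D^{(0)}$ equals $-\gamma\rho$.

The next lemma is a variant of results of \cite{bgs} and \cite{sai}.

\begin{lem}\label{lharm}
The space $\ke(\rho|C^0)/\imm(\gamma\rho|C^0)$ and the spaces $H^a(C^\bullet,\rho)$ for $a>0$ are Lefschetz with centre $n$.
\end{lem}
\begin{proof}
The maps $\rho$ and $\gamma$ have degree $1$ and commute with $L$. So each of them generates a two-dimensional representation of $\mathfrak{sl}_2$, with second basis vector $\rho'=[\Lambda,\rho]$ or $\gamma'=[\Lambda,\gamma]$. It follows that $\rho^\dagger=\sigma^{-1}\gamma\sigma=\pm\gamma'$, and likewise $\gamma^\dagger=\pm\rho'$.

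Let $a>0$. By Lemma \ref{lpos}, the space $\ch^a=\ke\rho\cap\ke\gamma'\subset C^a$ maps bijectively to $H^a(C^\bullet,\rho)$. The same lemma shows that $\ch^a$ is the kernel of $\Box=\rho\gamma'+\gamma'\rho$, because $\imm\rho$ and $\imm\gamma'$ are orthogonal. Now $\Box$ has degree $0$ and $[L,\Box]=\rho\gamma+\gamma\rho=0$. So $\Box$ commutes with $\mathfrak{sl}_2$. Thus $\ch^a$ is a subrepresentation, and hence is Lefschetz with centre $n$.

For $a=0$ our quotient is identified in the same way with $\ke\rho\cap\ke\gamma'\rho'$. It suffices to show that this is the subrepresentation $\ke\rho\cap\ke\rho'$. Let $\rho x=\gamma'\rho'x=0$, and put $y=\rho'x$. From $\rho^2=0$ we get $\rho y=-\rho'\rho x=0$, so $y\in\ch^1$. Then $Ly\in\ch^1$ too, and $\gamma y=[L,\gamma']y=0$. So $y$ lies in $\imm\rho'$ and is orthogonal to it. Hence $y=0$.
\end{proof}

\section{On weights over excellent schemes}\label{sweights}

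In \S\ref{strait} we prove that traits are nice. The two steps of the induction are carried out in \S\ref{sft} and \S\ref{salg}.

\subsection{Traits}\label{strait}

\begin{pr}\label{ptrait}
Any trait $T$ is nice.
\end{pr}
\begin{proof}
Let $j$ and $i$ be the inclusions of the generic point $\eta$ and of the closed point. Take $\delta(\eta)=1$. Let $V$ be a mixed motive over $\eta$, in the default normalization, that is pure of weight $m$. We must show that $M=j_{!*}(V[1])$ is pure. We have
$$i^*M=H^0(i^*j_*V)[1],\qquad i^!M=H^1(i^*j_*V)[-1].$$
So we need $H^0(i^*j_*V)$ to have weights $\le m$, and $H^1(i^*j_*V)$ to have weights $\ge m+2$.

This property is stable under Tate twists, retracts, and direct images from finite extensions of $T$. By Theorem 6.5 of \cite{dj}, we may therefore assume that $V=h^m(X_\eta)$, with $\pi:X\to T$ as in \S\ref{sharm}. Put $P=\pi_*\q_X$ and $\partial=i^*j_*j^*P$. There are $L$-equivariant exact sequences
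$$0\to J^m\to H^m\partial\to I^m\to0,\qquad 0\to A^m\to H^m\partial\to B^m\to0,$$
where
$$I^m=H^0(i^*j_*h^m(X_\eta)),\qquad J^m=H^1(i^*j_*h^{m-1}(X_\eta)),$$
$$A^m=\operatorname{Coker}(H^mi^!P\to H^mi^*P),\qquad B^m=\ke(H^{m+1}i^!P\to H^{m+1}i^*P).$$
Since $P$ has weight $0$, the object $A^m$ has weights $\le m$ and $B^m$ has weights $\ge m+1$. So it suffices to prove that $A\to I$ is an isomorphism, for then $J\cong B$ as well. We check this on realizations.

First, $A$ is Lefschetz with centre $n$. Indeed, the Mayer--Vietoris spectral sequence $h^b(D^{(a)})\Rightarrow H^{a+b}i^*P$ degenerates at $E_2$ for weight reasons. The image of $H^mi^!P$ in $H^mi^*P$ is pure of weight $m$, so it embeds into $h^m(D^{(0)})$. It is the image of the weight $m$ part of $H^mi^!P$. By the dual spectral sequence, that part is a quotient of $h^{m-2}(D^{(0)})(-1)$. Hence $A$ has an $L$-stable filtration whose factors are the spaces of Lemma \ref{lharm}.

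By hard Lefschetz for $X_\eta$, the spaces $I$ and $J$ are Lefschetz with centres $n$ and $n+1$. So $A\cap J=\ke(A\to I)$ is Lefschetz with centre $n$. If it were non-zero, a non-zero element of its lowest degree $n-k$ would be killed by $L^{k+1}$. This is impossible in $J$. Hence $A\to I$ is injective.

It remains to compare total dimensions. By absolute purity and duality, $H^*i^!P$ and $H^*i^*P$ have the same total dimension, so $\dim A=\dim B$. The spaces $I$ and $J$ are the invariants and the coinvariants of inertia in $H^*(X_\eta)$, so $\dim I=\dim J$. Thus $\dim A=\frac12\dim H^*\partial=\dim I$.
\end{proof}

\subsection{Schemes of finite type over a local scheme}\label{sft}

The proof below uses Artin vanishing in both directions for a generic Kummer twist, a device familiar from the work of Katz and Laumon \cite{kl}.

\begin{pr}\label{pft}
Assume that all local schemes of dimension $\le n$ are nice. Then any scheme of finite type over a local scheme $T$ of dimension $\le n$ is nice.
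\end{pr}
\begin{proof}
We use induction on $\dim T$; dimension $0$ is Proposition \ref{pfield}. By Proposition \ref{pnice}(I), it suffices to treat $\p^r_T$. For any scheme over a local base, let $i$ be the inclusion of the special fibre and $j$ that of its complement.

Let $M\in\mm(\p^r_T)$ be simple. If it is supported on the special fibre, then it is pure. Otherwise $M=j_{!*}j^*M$. By induction applied to the proper localizations of $T$, the object $j^*M$ is pure of some weight $m$. We must prove that $i^*M\in w_{\le m}$ and $i^!M\in w_{\ge m}$.

\emph{The functors $\Phi_a$.} Fix $0\le a\le r$. Consider the affine space over $T[\mu_l]$ with coordinates $t_k$ and $u_{bk}$, where $0\le k\le r$ and $1\le b\le a$. Let $T'$ be its local scheme at a generic point of the special fibre. Then $\dim T'=\dim T$, so $T'$ is nice. Normalize $\delta$ to be $0$ at the closed points of $T$ and $T'$.

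Let $P\subset\p^r_{T'}$ be given by the $a$ equations $\sum_ku_{bk}x_k=0$, and let $\pi:P\to T'$ be the projection. Put $F=\sum t_kx_k^l$, and let $c:\tilde P\to P$ be the cyclic cover $y^l=F$. The projection $q:\tilde P\to\p^r_T$ is a localization of a smooth morphism: where $x_k\neq0$, the equations can be solved for $t_k$ and the $u_{bk}$. With our normalization $q^*[-a]$ is $t$-exact. Let $e$ be the projector onto $\mu_l$-invariants, and put
$$G=(1-e)\,c_*q^*[-a],\qquad\Phi_a=\pi_*G:\dmc(\p^r_T)\to\dmc(T').$$
The same formulas define functors over the closed point of $T$ and over its complement. They have the following properties.

(a) $\Phi_a$ commutes with $j^*$, $i^*$ and $i^!$, and $\Phi_a[a]$ is weight-exact. This follows from Proposition \ref{pfacts}(I,II), since $\pi c$ is projective.

(b) $\Phi_a$ is $t$-exact. We check this on sheaves. The functor $G$ is $t$-exact. Its values restrict to zero on $\{F=0\}$, over which $c$ is a universal homeomorphism. Since $G$ commutes with duality up to a twist, their $!$-restrictions to $\{F=0\}$ vanish too. So $\pi_*G$ is both the $*$- and the $!$-direct image from $\{F\ne0\}$. That scheme is affine over $T'$, and Proposition \ref{pfacts}(III) applies.

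(c) If $N$ is a simple object over the special fibre whose support has dimension $a$, then $\Phi_aN\neq0$. Indeed, the generic linear subspace meets the support in a non-empty finite set of points. These lie over the generic point of the support, and $F$ does not vanish at them.

\emph{Conclusion.} An intermediate extension is characterized by the conditions $i^*M\in t_l^{\le-1}$ and $i^!M\in t_l^{\ge1}$. So (a) and (b) give $\Phi_aM=j_{!*}\Phi_aj^*M$. This object is pure of weight $m-a$ by Proposition \ref{pnice}(II.2).

Let $N$ be a simple subquotient of $H^ki^*M$, of weight $m'$, and let $a$ be the dimension of its support. Then $\Phi_aN$ is a non-zero subquotient of $H^ki^*\Phi_aM$, and it is pure of weight $m'-a$. Hence $m'\le m+k$. The special fibre is nice, so $i^*M\in w_{\le m}$ by Proposition \ref{pnice}(II.1). The same argument gives $i^!M\in w_{\ge m}$.
\end{proof}

\subsection{Algebraization and the end of the induction}\label{salg}

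We use the following theorem of Gabber (Th\'eor\`eme 3.1.3 of Expos\'e V of \cite{ilo}).

\begin{theo}\label{talg}
Let $X$ be a normal complete local scheme of dimension $n\ge2$, and let $Z\subset X$ be a proper closed subset. After replacing $X$ by a normal local finite cover and $Z$ by its preimage, the following holds. There are a regular complete local scheme $T$ of dimension $n-1$, a dominant morphism $X_1\to T$ of finite type, and a point $x_1\in X_1$, such that $X\cong\spe\widehat{\mathcal O}_{X_1,x_1}$ and $Z$ is the preimage of a closed subset of $X_1$.
\end{theo}

A motive over $X$ descends only to a smooth $X_1$-scheme $X_2$, and the morphism $X\to X_2$ is usually not flat. This is the difficulty described in Remark 2.1.2(IV.2) of \cite{bmm}. The next lemma resolves it.

\begin{lem}\label{ltransfer}
Let $X\stackrel g\to X_2\stackrel q\to X_1$ be morphisms of integral schemes. Suppose that $qg$ is regular and that $q$ is smooth and surjective with geometrically connected fibres. Take $\delta=-\operatorname{codim}$ on all three schemes. Let $U_1\subset X_1$ be a regular dense open subset, and denote the inclusions of its preimages by $j$. Let $\cv$ be a lisse $\ql$-sheaf on $q^{-1}U_1$ that has a lattice whose reduction modulo $l$ is a pullback from $U_1$. Then the following hold.

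1. $g^*j_{!*}\cv\cong j_{!*}g^*\cv$.

2. Let $i$ denote the inclusions of the fibres over a closed point of $X_1$. Then $i^!j_{!*}\cv$ has lisse cohomology, and $g^*i^!j_{!*}\cv\to i^!g^*j_{!*}\cv$ is an isomorphism.
\end{lem}
\begin{proof}
Let $W\subset X_1$ be locally closed. Call an $\fl$-complex on $q^{-1}W$ \emph{admissible} if it lies in the triangulated category generated by the pullbacks of constructible sheaves on $W$.

If $Y\subset W$ is connected, then $\pi_1(q^{-1}Y)\to\pi_1(Y)$ is surjective. So lisse subquotients of pullbacks of lisse sheaves are pullbacks. Therefore a complex is admissible if and only if $W$ has a stratification such that, over the preimage of each stratum, the cohomology sheaves are lisse and their simple constituents are pullbacks.

Call a $\ql$-complex admissible if it has a $\zl$-model $K$ with $K\otimes^L\fl$ admissible. For example, $\cv$ is admissible. Such a $K$ has lisse cohomology over the preimages of the strata. There $H^b(K)/l$ and the $l$-torsion of $H^{b+1}(K)$ are lisse subquotients of $H^b(K\otimes^L\fl)$. So the ordinary truncations preserve admissibility.

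Let $u$ be an immersion of subschemes of $X_1$. The functors $u^*$, $u_*$ and $u^!$ preserve admissibility, and on admissible complexes they commute with $g^*$. Indeed, both claims can be checked modulo $l$, and then for pullbacks from $X_1$. For these they follow from base change along the regular morphisms $q$ and $qg$.

Now construct $j_{!*}\cv$ one stratum at a time. Suppose that over an open $W\supset U_1$ it is an admissible complex $K$ for which assertion 1 holds. Choose a regular connected $Y$, open in $X_1\setminus W$ and of codimension $c$. Let $u:W\to W\cup Y$ be the inclusion. Shrinking $Y$, we may assume that $u_*K$ has lisse cohomology on $q^{-1}Y$.

The preimages of $Y$ in $X_2$ and in $X$ are regular of pure codimension $c$ (or empty). So on both schemes the intermediate extension over $W\cup Y$ is obtained from $u_*$ by the ordinary truncation $\tau_{<c}$ along the preimage of $Y$ (1.4.23 of \cite{bbd}). Hence it is admissible and commutes with $g^*$. Noetherian induction shows that $j_{!*}\cv$ is admissible and proves 1. Assertion 2 follows from admissibility.
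\end{proof}

\begin{theo}\label{tnice}
Any $(S,\delta)$ is nice.
\end{theo}
\begin{proof}
By Proposition \ref{pnice}(I) we may assume that $S$ is local, with closed point $x$. We use induction on $n=\dim S$. For $n=0$ see Proposition \ref{pfield}.

Let $n\ge1$. Replacing $S$ by the support of a simple object, we have to prove the following. If $S$ is integral and $V$ is a pure object of weight $m$ in the heart over its generic point, then $M=IC_S(V)$ satisfies
\begin{equation}\label{ex}
x^*M\in w_{\le m},\qquad x^!M\in w_{\ge m}.
\end{equation}
The conditions at the other points hold by induction.

\emph{Reductions.} The completion $\widehat S\to S$ is regular and does not change $x^*M$ and $x^!M$. So we may replace $S$ by an irreducible component $X$ of $\widehat S$. We may also replace $X$ by its normalization in any finite extension of its function field, since $V$ is a retract of the direct image of its pullback. For $n=1$ we conclude by Proposition \ref{ptrait}.

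Let $n\ge2$, and take $\delta=-\operatorname{codim}$. After a finite extension, $V$ extends over a dense open $U$ as a retract of $f_*\q_Y(r)[2r+m]$. Here $f:Y\to U$ is smooth and projective, and all the sheaves $R^bf_*\fl$ are constant. These properties persist under further finite covers. Apply Theorem \ref{talg} to $Z=X\setminus U$. We may assume that $X_1$ is affine, normal and integral, and that $U$ is the preimage of a regular open $U_1\subset X_1$.

\emph{Descent to a scheme of finite type.} By Popescu's theorem \cite{pop}, $X$ is a filtered limit of smooth affine $X_1$-schemes. So there is a factorization $X\stackrel g\to X_2\stackrel q\to X_1$, with $q$ smooth, such that $f$, the trivializations of the $R^bf_*\fl$, and the projector defining $V$ descend to $U_2=q^{-1}U_1$.

The point $y=g(x)$ has the same residue field as $x$ and $x_1$. After passing to an \'etale neighbourhood of $x_1$ with the same residue field, $q$ has a section through $y$. Replace $X_2$ by the union of the components of the fibres that meet this section. This is an open subscheme (EGA IV, 15.6.5), and it contains $g(X)$. Now $q$ has geometrically connected fibres.

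The descended motive $V_2$ is pure of weight $m$, because $U_2$ is regular. Its realization is a lisse sheaf in degree $0$, since $U_2$ is connected. It has a lattice whose reduction is a Tate twist of a constant sheaf. By induction and Proposition \ref{pft}, the scheme $X_2$ is nice. So $M_2=j_{!*}V_2$ is pure of weight $m$.

\emph{Conclusion.} Lemma \ref{ltransfer}(1) shows that $g^*M_2$ is the intermediate extension of $V$, that is, $g^*M_2\cong M$. Hence $x^*M=y^*M_2\in w_{\le m}$.

Let $N=i^!M_2$ be the $!$-restriction of $M_2$ to the smooth variety $q^{-1}(x_1)$, and let $e$ be the dimension of that variety. By Lemma \ref{ltransfer}(2) and the conservativity of $R$, we have $x^!M\cong y^*N$. Since $R(N)$ has lisse cohomology, the purity morphism $y^*N(-e)[-2e]\to y^!N$ is an isomorphism too. Finally, $y^!N=y^!M_2\in w_{\ge m}$. This proves (\ref{ex}).
\end{proof}

\section{On extensions of mixed motivic sheaves}\label{sext}

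In \S\ref{sextf} we prove assertion III of the Main Theorem for fields. In \S\ref{skum} we establish the lemma on Kummer twists, and in \S\ref{sextg} we treat the general case.

\subsection{Yoneda morphisms; the case of fields}\label{sextf}

Let $M,N$ lie in the heart of a bounded $t$-structure, and let $n\ge1$. Call $f:M\to N[n]$ a \emph{Yoneda morphism} if it comes from $\ext^n(M,N)$. These morphisms are preserved by $t$-exact functors and by composition with morphisms of the heart. We use the following standard facts (cf.\ 3.1.16 and 3.1.17 of \cite{bbd}).

1. All morphisms of degree $1$ are Yoneda. A Yoneda morphism is killed by some monomorphism $N\to N'$, and also by some epimorphism $M'\to M$.

2. Suppose that all morphisms of degree $n-1$ are Yoneda. Then a morphism of degree $n$ that is killed by a monomorphism or by an epimorphism is Yoneda. So it is enough that it becomes Yoneda after composition with one of these.

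3. If all morphisms of positive degree are Yoneda, then all the maps $\ext^n(M,N)\to\ho(M,N[n])$ are bijective.

\begin{pr}\label{pextf}
Over a field all morphisms of positive degree are Yoneda.
\end{pr}
\begin{proof}
Tubach proved that if the motivic $t$-structure exists over all fields of characteristic $0$, then $\dmc(K)\cong D^b(\mm(K))$ for all of them (the last theorem of the introduction of \cite{tub}). So we consider characteristic $p>0$. Since the tensor product is $t$-exact, duality reduces us to morphisms $f:\q\to M[n]$.

\emph{The field $\fp$.} We show that $\ho(\q,M[n])=0$ for $n>0$, by the Frobenius argument of Soul\'e and Geisser \cite{gei}. By Proposition \ref{pfield} we may take $M=h^i(Y)(r)$. If $i=2r$, the group vanishes for weight reasons. The Frobenius of $Y$ acts on the motivic cohomology $H^*(Y,\q(r))$ as $p^r$. Since $h(Y)$ is the sum of its shifted cohomology objects, our group is an equivariant subquotient of this motivic cohomology. If $i\ne2r$, then $\mathrm{Frob}-p^r$ is an automorphism of $h^i(Y)$, by the Weil conjectures and the conservativity of $R$. So the group vanishes in this case too.

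\emph{Finite extensions.} Let $g:\spe K\to\spe k$ be finite and separable. Then $f$ is a retract of $g^*g_*f$, so the statement passes from $k$ to $K$. Purely inseparable extensions do not change the category.

\emph{The extension $k(t)/k$.} Assume the statement for $k$, and use induction on $n$. Spread $f$ out over an open subscheme $\pi:U\to\spe k$ of the affine line, so that $R(M)$ is a lisse sheaf in degree $0$. Then $G=\pi_*M$ has cohomology in degrees $0$ and $1$ only.

Choose an epimorphism $E\to H^1G$ that kills the morphism $H^1G\to H^0G[2]$. It lifts to $E[-1]\to G$, and this gives a triangle $M\to M'\to\pi^*E$. The induced map $H^1G\to H^1\pi_*M'$ is zero. So the image of $f$ in $\ho(\q,M'[n])$ factors as
$$\q\to\pi^*(H^0\pi_*M')[n]\to M'[n],$$
where the first arrow comes from $k$. At the generic point of $U$ this composite is Yoneda, and $M\to M'$ is a monomorphism. So $f$ is Yoneda.

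These steps cover finitely generated fields. The general case follows by continuity.
\end{proof}

\subsection{Kummer twists}\label{skum}

Let $g$ be a function on $S$. Let $i:Z\to S$ be its zero locus and $j:U\to S$ the complement. The functors $j_!$ and $j_*$ are $t$-exact. The class of $g$ in $H^1(U,\q(1))$ defines the Kummer motive $\ck$, an extension of $\q$ by $\q(1)$. Put $\ck_a=\operatorname{Sym}^a\ck$. It is a successive extension of the $\q(b)$ for $0\le b\le a$, and it maps to $\q$.

The sheaf $R(\ck_a)$ has the usual nilpotent operator $s:R(\ck_a)(1)\to R(\ck_a)$. Its geometric stalks are free of rank one over $\ql[s]/s^{a+1}$. If $g$ has order $e$ along a divisor, then a generator of the tame inertia acts as $\exp(es)$.

For varieties over a field the following is Beilinson's key lemma on unipotent nearby cycles \cite{beilg}.

\begin{lem}\label{lkum}
Let $M\in\mm(U)$, and put $A_a=\ke\bigl(j_!(M\otimes\ck_a)\to j_*(M\otimes\ck_a)\bigr)$. Then the morphism $A_a\to A_0$ is zero for $a\gg0$.
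\end{lem}
\begin{proof}
We work with realizations. For $F\in D^b_c(U,\ql)$ put $C(F)=\co(j_!F\to j_*F)$. We claim that there is $b$ such that $s^b$ kills the cohomology sheaves of $C(F\otimes\ck_a)$ for all $a$.

This claim implies the lemma. Indeed, these complexes are bounded uniformly in $a$. So a fixed power of $s$ is zero on them in the derived category, and hence on $A_a$. Now $s^a$ factors as $A_a(a)\to A_0(a)\hookrightarrow A_a$. So $A_a\to A_0$ is zero for large $a$.

The claim is stable under extensions. So we may assume that $F=u_!\cv$, where $u:W\to U$ is an immersion, $W$ is normal, and $\cv$ is lisse. Replacing $S$ by the closure of $W$, we may assume that $W$ is open.

We use Gabber's local uniformization theorem (Th\'eor\`eme 1.1 of Expos\'e VII of \cite{ilo}): an excellent scheme with a nowhere dense closed subset has an $h$-covering by regular schemes on which that subset becomes a strict normal crossings divisor. Applying it repeatedly, we obtain an $h$-hypercovering $\epsilon:S_\bullet\to S$ by regular schemes with the following property. On each component the preimage of $W$ is either empty or the complement of a strict normal crossings divisor, and a lattice in $\cv$ becomes constant modulo $l$.

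Extension by zero commutes with pullback. So cohomological descent, over $S$ for $j_!$ and over $U$ for $j_*$, gives
$$C(F\otimes\ck_a)\cong R\epsilon_*\,C(\epsilon^*(F\otimes\ck_a)).$$
Only finitely many $S_n$, independent of $a$, contribute in the relevant degrees. So we may assume that $S$ is one of these components. Write $S\setminus W=Z\cup D$, where $D$ is the union of the remaining components of the divisor. We compute the stalk of $j_*(F\otimes\ck_a)$ at a geometric point $x$ of $Z$.

If $x\in D$, the stalk is zero. Indeed, modulo $l$ and locally at $x$, the sheaf $\cv\otimes\ck_a$ is a successive extension of constant sheaves. The sheaf $u_!\fl$ is resolved by the constant sheaves on $U$ and on the intersections of components of $D\cap U$. By absolute purity, the direct images of those passing through $x$ all have the same stalk at $x$. So the total complex of stalks is acyclic.

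If $x\notin D$, absolute purity identifies the stalk with the cohomology of the local tame group $\zl(1)^c$ with coefficients in $\cv\otimes\ql[s]/s^{a+1}$. The inertia generator of a component of $Z$ through $x$ acts as $T\otimes\exp(es)$ with $e>0$. It acts trivially on the cohomology. So the cohomology is killed by $\chi(\exp(-es))$, where $\chi$ is the characteristic polynomial of $T$. This power series has order at most the rank of $\cv$, which proves the claim.
\end{proof}

\begin{coro}\label{cepi}
For any $M\in\mm(S)$ there is an epimorphism $M'\to M$ in $\mm(S)$ such that $H^{-1}i^*M'\to H^{-1}i^*M$ is zero.
\end{coro}
\begin{proof}
Take $a\gg0$, and let $M'$ be the fibre product of $M$ and $j_*(j^*M\otimes\ck_a)$ over $j_*j^*M$. The projection $M'\to M$ is an epimorphism, since $j_*$ is exact. The object $H^{-1}i^*M=\ke(j_!j^*M\to M)$ is contained in the object $A_0$ for $j^*M$. Likewise $H^{-1}i^*M'\subset A_a$. Now apply Lemma \ref{lkum}.
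\end{proof}

\subsection{The comparison theorem}\label{sextg}

\begin{theo}\label{text}
For any $(S,\delta)$, all morphisms $f:M\to N[n]$ with $M,N\in\mm(S)$ and $n\ge1$ are Yoneda.
\end{theo}
\begin{proof}
We use induction on $n$, for all schemes at once. For a fixed $n\ge2$ we use induction on $\dim S$.

\emph{We may assume that $N$ is simple.} Indeed, let $N$ be an extension of $N_2$ by $N_1$, and suppose that the statement is known for both. An epimorphism onto $M$ kills the composite of $f$ with $N\to N_2$. Then $f$ lifts to $N_1[n]$, and a second epimorphism kills it.

\emph{We may replace $S$ by its local scheme $S_y$ at the generic point $y$ of the support of $N$.} Indeed, suppose that over $S_y$ a monomorphism $N\to N'$ kills $f$. By continuity and truncation, it extends over an affine open neighbourhood $u:U\to S$ of $y$ to a non-zero morphism $u^*N\to N''$ in $\mm(U)$ that kills $u^*f$. Since $u$ is affine, $u_*N''\in\mm(S)$. The adjoint morphism $N\to u_*N''$ kills $f$. It is a monomorphism because $N$ is simple.

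So let $S$ be local, with $N$ supported at the closed point. If $\dim S=0$, apply Proposition \ref{pextf}. Otherwise choose a function $g$ in the maximal ideal whose zero locus $i:Z\to S$ has smaller dimension. Write $N=i_*N_Z$, and take $M'\to M$ as in Corollary \ref{cepi}. The objects $i^*M'$ and $i^*M$ have cohomology in degrees $-1$ and $0$ only. So the composite $i^*M'\to i^*M\to N_Z[n]$ factors through a morphism $H^0i^*M'\to N_Z[n]$. The latter is Yoneda by induction. Hence so is the composite $M'\to M\to N[n]$, and therefore so is $f$.
\end{proof}

Proposition \ref{pexist} and Theorems \ref{tnice} and \ref{text} prove the Main Theorem under the standing assumption.

\section{Supplements}\label{ssupl}

In \S\ref{sl} we remove the dependence on $l$, and so finish the proof of the Main Theorem. In \S\ref{scons} we record some consequences and explain the role of dimension functions.

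\subsection{Changing $l$; schemes over $\spe\z$}\label{sl}

Suppose that $t_l$ exists over a field $K$, and let $l'\neq\operatorname{char}K$ be another prime. The Betti numbers of a Chow motive do not depend on the prime: specialize to a finite field and apply Theorem 2 of \cite{km}. By Proposition \ref{pfield}, simple objects of $\mm(K)$ are shifts of Chow motives. So their $l'$-adic realizations are non-zero and lie in degree $0$. Hence the $l'$-adic realization is $t$-exact and conservative, that is, $t_{l'}$ exists and equals $t_l$. We denote this $t$-structure by $t$.

For any $(S,\delta)$ as in the Main Theorem, the motivic $t$-structure is now defined by
\begin{equation}\label{ept}
\begin{aligned}
M\in t^{\le0}&\iff x^*M\in t^{\le-\delta(x)}\ \text{ for all }x\in S,\\
M\in t^{\ge0}&\iff x^!M\in t^{\ge-\delta(x)}\ \text{ for all }x\in S.
\end{aligned}
\end{equation}
If a prime $l$ is invertible on $S$, this is $t_l$. In general it is the $t$-structure glued from $t_2$ over $S[1/2]$ and $t_3$ over the complement (1.4.10 of \cite{bbd}). This proves I.

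Restriction to the open cover $S[1/2]\cup S[1/3]$ is $t$-exact and conservative. So objects of $\mm(S)$ have finite length, and direct images along affine open immersions are $t$-exact. Proposition \ref{pnice}(I) and the first two reductions in the proof of Theorem \ref{text} therefore apply to $S$. They reduce II and III to the local schemes of $S$, and on each of those some prime is invertible. The Main Theorem is proved.\qed

\subsection{Some consequences}\label{scons}

\begin{coro}
Let $S$ be as in the Main Theorem.

1. Every object of $\mm(S)$ has a functorial finite filtration whose $m$-th factor is semisimple and pure of weight $m$.

2. If $f:Y\to S$ is projective and $Y$ is regular, then $f_*\q_Y$ is a direct sum of shifts of simple objects $IC_X(V)$, for integral closed subschemes $X\subset S$.

3. If $l$ is invertible on $S$, the Chow-weight spectral sequences for perverse $l$-adic homology degenerate at $E_2$. This is the conclusion of Conjecture 2.5.3 of \cite{bmm}.

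4. If $S$ is regular and connected and $\delta=-\operatorname{codim}$, then
$$\ext^n_{\mm(S)}(\q_S,\q_S(r))\cong K_{2r-n}(S)^{(r)}_{\q}.$$
\end{coro}
\begin{proof}
Assertions 1--3 follow from transversality by Proposition 1.4.2(II) of \cite{bmm}. Assertion 4 follows from III and the description of the motivic cohomology of regular schemes in Corollary 14.2.14 of \cite{cd}.
\end{proof}

\begin{rema}\label{rsharp}
1. Suppose that for some function $\delta:S\to\z$ the formulas (\ref{ept}) define a bounded $t$-structure transversal to $w$. Then $\delta$ is a dimension function. Indeed, let $x$ be an immediate specialization of $y$, and let $M$ be the simple object extending $\q_y[\delta(y)]$. It is pure. Let $j$ be the inclusion of $y$ into the local scheme of $\overline{\{y\}}$ at $x$. The objects $x^*M$ and $x^!M[1]$ are the truncations of $x^*j_*\q_y[\delta(y)]$ in degrees $<-\delta(x)$ and $\ge-\delta(x)$. The object $x^*j_*\q_y$ has a non-zero $H^0$ of weight $0$ and a non-zero $H^1$ of weight $2$. Purity forces the truncation to separate them, and so $\delta(y)=\delta(x)+1$.

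2. We used the hypothesis of the Main Theorem for every residue characteristic of $S$. We do not know whether its characteristic $0$ case implies the others.
\end{rema}

\begin{thebibliography}{99}

\bibitem{beilh} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987), 1--26.

\bibitem{beilp} A. Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math. 1289 (1987), 27--41.

\bibitem{beilg} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289 (1987), 42--51.

\bibitem{beiln} A. Beilinson, \emph{Remarks on Grothendieck's standard conjectures}, Contemp. Math. 571 (2012); arXiv:1006.1116.

\bibitem{bbd} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{bg} S. Bloch, D. Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971).

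\bibitem{bgs} S. Bloch, H. Gillet, C. Soul\'e, \emph{Algebraic cycles on degenerate fibers}, in: Arithmetic Geometry (Cortona, 1994), Cambridge Univ. Press, 1997.

\bibitem{brel} M. Bondarko, \emph{Weights for relative motives: relation with mixed complexes of sheaves}, Int. Math. Res. Not. (2014); arXiv:1007.4543.

\bibitem{bmm} M. Bondarko, \emph{Mixed motivic sheaves (and weights for them) exist if `ordinary' mixed motives do}, Compos. Math. 151 (2015); arXiv:1105.0420.

\bibitem{bp} P. Brosnan, G. Pearlstein, \emph{Jumps in the Archimedean height}, Duke Math. J. 168 (2019).

\bibitem{cdet} D.-C. Cisinski, F. D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).

\bibitem{cd} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{gab} O. Gabber, \emph{Notes on some $t$-structures}, in: Geometric Aspects of Dwork Theory, de Gruyter, 2004.

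\bibitem{gei} T. Geisser, \emph{Tate's conjecture, algebraic cycles and rational $K$-theory in characteristic $p$}, $K$-Theory 13 (1998).

\bibitem{ilo} L. Illusie, Y. Laszlo, F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem{ja} U. Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107 (1992).

\bibitem{dj} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem{kl} N. Katz, G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).

\bibitem{km} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem{kle68} S. Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

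\bibitem{kle69} S. Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES 36 (1969).

\bibitem{pop} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem{sai} M. Saito, \emph{Monodromy filtration and positivity}, arXiv:math/0006162.

\bibitem{tho} R. Thomas, \emph{Nodes and the Hodge conjecture}, J. Algebraic Geom. 14 (2005).

\bibitem{tub} S. Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.

\end{thebibliography}

\end{document}
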